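\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{plain}
\newtheorem{step}{Step}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\En}{\mathcal E}

\title{A hyperbolic graph of free groups that is not virtually indicable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a hyperbolic group that splits as a finite tree of finite rank free groups, and in which every finite index subgroup has finite abelianization. More generally, each of its isometric actions on a finite-dimensional Euclidean space has a fixed point. Thus a hyperbolic group with a hierarchy need not be large, virtually poly-free or virtually special.
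\end{abstract}

\section{Introduction}

A \emph{graph of free groups} is a finite graph of groups whose vertex and edge groups are free of finite rank. It is \emph{algebraically clean} if the edge groups are free factors of the adjacent vertex groups. Jankiewicz and Schreve \cite{JS} showed that algebraically clean graphs of free groups have several properties of virtually special groups: they are virtually residually $p$-finite for each prime $p$, cohomologically good, and normally poly-free. Some hypothesis is needed, since the simple groups of Burger and Mozes \cite{BM} are graphs of free groups.

The Burger--Mozes groups contain flats, and it is natural to ask whether hyperbolicity can replace cleanness. If the edge groups are quasiconvex, then the group is virtually special by Wise's hierarchy theorem \cite{Wise21}. Wise asked what happens without quasiconvexity \cite[Problems 13.5 and 13.15]{Wise14}; see also \cite[Question 1.4]{Mj}. Virtual specialness is known for several classes with distorted edge groups. These include hyperbolic free-by-cyclic groups \cite{HW}, hyperbolic mapping tori of hyperbolic groups \cite{DKM} and certain surface-by-free groups \cite{Mj}. It has recently been announced for hyperbolic ascending HNN extensions of free groups and hyperbolic one-relator groups \cite{OAI1}.

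\subsection{Virtual indicability}
A group is \emph{virtually indicable} if some finite index subgroup maps onto $\mathbb Z$, and \emph{large} if some finite index subgroup maps onto a nonabelian free group. Virtual indicability is among the weakest consequences of either cleanness or virtual specialness for an infinite group. It holds for every HNN extension, and for every nontrivial amalgam over a separable subgroup. We show that it can fail for hyperbolic graphs of free groups.

\begin{Theorem}\label{thm:main}
There is a nonelementary hyperbolic group $\Gamma$ which is the fundamental group of a finite tree of finite rank free groups, and in which every finite index subgroup has finite abelianization.
\end{Theorem}

Non-hyperbolic graphs of free groups with this property have long been known. Besides the Burger--Mozes groups, there are the torsion-free finite index subgroups of $\mathrm{SL}_2(\mathbb Z[1/p])$ \cite{Serre}.

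\subsection{Fixed points}
Theorem~\ref{thm:main} follows from a stronger statement.

\begin{Theorem}\label{thm:fix}
The group $\Gamma$ has a finite rank free subgroup $V$ such that, for every isometric action of $\Gamma$ on a finite-dimensional Euclidean space,
$$\Fix(\Gamma)=\Fix(V)\neq\emptyset .$$
\end{Theorem}

\begin{Corollary}\label{cor:main}
The group $\Gamma$ has the following properties.
\begin{enumerate}
\item It is not large, not virtually locally indicable and not virtually poly-free.
\item It is not virtually special, and it does not act properly and cocompactly on a CAT(0) cube complex.
\item Each finite index subgroup is residually $p$-finite for at most finitely many primes $p$.
\item It has finitely many conjugacy classes of homomorphisms to each compact Lie group.
\item The free subgroup $V$ maps onto every finite quotient of $\Gamma$.
\end{enumerate}
\end{Corollary}

We do not know whether $\Gamma$ is residually finite or linear. A hyperbolic group that is not residually finite was announced in \cite{OAI2}; we make no use of that result or of \cite{OAI1}.

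\subsection{Outline}
The proof has three parts. The first is a rigidity statement for energy minimizing cocycles of a free group of large rank under Nielsen moves (Section~\ref{sec:nielsen}). The use of harmonic cocycles follows Shalom \cite{Shalom}. The statement is related to property (T) for $\Aut(F_n)$ \cite{KNO,KKN}, but our proof is direct and does not use that theorem.

The second part transfers this rigidity to a hyperbolic group $\Gamma_0$ (Sections~\ref{sec:construction}--\ref{sec:fix}). We start from a mapping torus of many copies of a generating set of $\Aut(F_n)$, pass to a large finite cover, and insert auxiliary loops in a small fraction of the $2$-cells. The insertions are frequent enough to destroy all flats, but too sparse to change the energy of a cocycle appreciably.

The group $\Gamma_0$ still maps onto a free group. The third part (Section~\ref{sec:main}) removes this quotient with small cancellation relations that turn each loop of the underlying graph into a leaf. Here we use that a subgroup which is conjugated into a subgroup of itself has the same fixed space as that subgroup in finite dimensions. In the setting of finite quotients this observation goes back to Blass and Neumann \cite{BN}, and counting arguments of this kind underlie the examples of Bhattacharjee \cite{Bh}.

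\section{Graphs of groups}

\subsection{Hallways}
Let $X$ be a finite graph of spaces whose vertex and edge spaces are finite connected graphs. We orient each edge, and call its two attaching maps the \emph{tail map} and the \emph{head map}. They are assumed to be $\pi_1$-injective, so they lift to quasi-isometric embeddings of trees.

A \emph{$\rho$-hallway} consists of a path without backtracking in the Bass--Serre tree, whose edges we call \emph{steps}, and a geodesic $p_i$ in the tree over each of its vertices, called a \emph{cross-section}. For each step we require a geodesic in the edge tree whose two images have endpoints within $\rho$ of the endpoints of the adjacent cross-sections. We write $O(1)$ for a quantity bounded in terms of $X$, $\rho$ and the number of steps. A property of a cross-section holds \emph{coarsely} if it holds after $O(1)$ edges are removed from both ends. Adjacent cross-sections satisfy $|p'|\geq c|p|-O(1)$, where $c>0$ depends only on $X$. The hypothesis below implies the flaring condition of Bestvina and Feighn.

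\begin{Theorem}[\cite{BF}]\label{thm:BF}
Suppose there are $c>0$ and $\gamma>1$ such that, for all $m$ and $\rho$, every $\rho$-hallway $p_{-m},\dots,p_m$ satisfies
$$\max\{|p_{-m}|,|p_m|\}\geq c\gamma^m|p_0|-O(1).$$
Then $\pi_1X$ is hyperbolic.
\end{Theorem}

\subsection{Codes}
A \emph{code} of length $\lambda$ in a nonabelian free group is a finite list of reduced words of length $\lambda$, such that no word of length at least $\lambda/100$ occurs in two different places in these words and their inverses. It is standard that $N$ random reduced words form a code with probability tending to $1$ as $\lambda\to\infty$, provided $N\leq e^{c\lambda}$ for a suitable $c>0$; see \cite{Oll}.

A reduced product of $\ell$ code words has length at least $\lambda\ell/2$. The \emph{folded graph} of a code is the Stallings graph of the subgroup it generates. It consists of a tree of radius less than $\lambda/100$ and one arc for each word.

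\begin{Lemma}\label{lem:code}
A reduced word of length $\lambda$ labels at most one path in the folded graph. In particular, a code freely generates a malnormal subgroup.
\end{Lemma}
\begin{proof}
Such a path has a subpath of length at least $0.49\lambda$ inside one arc. The corresponding part of a second path with the same label has a subpath of length at least $0.2\lambda$ inside one arc. These occurrences are in the same place, so the paths agree.
\end{proof}

We write $\|w\|$ for cyclically reduced length.

\begin{Lemma}\label{lem:generic}
Let $A$ and $E$ be nonabelian free groups of finite rank. There is an embedding $\kappa:E\to A$, sending the basis of $E$ to a code of some length $\lambda$, such that for all $\alpha\in\Aut(A)$ and $w\in E-\{1\}$:
\begin{enumerate}
\item $\|\alpha\kappa(w)\|\geq 2\|w\|$;
\item if $\alpha\kappa(w)$ is conjugate into $\kappa(E)$, then $\alpha$ is inner.
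\end{enumerate}
\end{Lemma}
\begin{proof}
Choose the words at random and let $\lambda\to\infty$. With probability tending to $1$, their images under all signed permutations of the basis together form a code, the cancellation between two of them is $o(\lambda)$, and their two-letter subwords are nearly equidistributed. The cyclic reduction of every $\kappa(w)\neq1$ is then \emph{strictly minimal} by \cite[Lemma 4.8]{KSS}. By \cite[Theorem A(3)]{KSS}, a strictly minimal word is shortest in its $\Aut(A)$-orbit, and the other shortest words are cyclic permutations of its images under signed permutations. This gives (1).

Suppose that $\alpha\kappa(w)$ is conjugate to $\kappa(w')$. Then $\kappa(w')$ is conjugate to the image of $\kappa(w)$ under a signed permutation, which must be trivial by the code condition. So $\alpha$ fixes the conjugacy class of $\kappa(w)$. By uniqueness of roots and malnormality, we may assume that $\kappa(w)$ is not a proper power. By \cite[Theorem B(4)]{KSS}, a strictly minimal word that is not a proper power, and is not conjugate to its image under any nontrivial signed permutation, has a conjugacy class with trivial stabilizer in $\mathrm{Out}(A)$.
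\end{proof}

\section{Cocycles and Nielsen moves}\label{sec:nielsen}

From now on $n=10^6$, and $A$ is the free group of rank $n$. Let $\pi$ be an orthogonal representation of $A$ on a real Hilbert space. A \emph{cocycle} is a map $b$ with $b(uw)=b(u)+\pi(u)b(w)$. Its \emph{energy} with respect to a basis $B$ is $\sum_{x\in B}|b(x)|^2$. This is a positive definite quadratic form in $b$, and it does not change if elements of $B$ are inverted.

\begin{Proposition}\label{prop:nielsen}
Let $\mathcal C$ be an affine space of cocycles that is closed under adding coboundaries. Suppose that for every basis $B$ the energy has a minimizer $b_B\in\mathcal C$, and that
\begin{equation}\label{eq:inv}
\langle b_B(w),b_{B'}(w')\rangle=\langle b_{\alpha B}(\alpha w),b_{\alpha B'}(\alpha w')\rangle
\end{equation}
for all bases $B,B'$, all $w,w'\in A$ and all $\alpha\in\Aut(A)$. Then $b_B=0$.
\end{Proposition}

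\begin{proof}
Suppose not. By \eqref{eq:inv} we can rescale so that $|b_B(x)|=1$ for all $B$ and all $x\in B^{\pm1}$. Similarly, $\eta=\langle b_B(x),b_B(x')\rangle$ is the same for all $x,x'\in B^{\pm1}$ with $x'\neq x^{\pm1}$. Varying $b_B$ by coboundaries gives $\sum_{x\in B^{\pm1}}b_B(x)=0$. Pairing this with one of its terms shows that
\begin{equation}\label{eq:eta}
-\tfrac1{n-1}\leq\eta\leq0 .
\end{equation}

\begin{step} A Nielsen move changes the minimizer very little.\end{step}
Write $B=\{y,x_1,\dots,x_m\}$, where $m=n-1$. For $I\subseteq\{1,\dots,m\}$, let $B_I$ be obtained by replacing $x_i$ with $y^{-1}x_i$ for $i\in I$, and put $b_I=b_{B_I}$. Define unit vectors
$$f_I=b_I(y),\qquad
v_{i,I}=\begin{cases} b_I(x_i)& i\notin I,\\ b_I(x_i)-b_I(y)=\pi(y)b_I(y^{-1}x_i)& i\in I.\end{cases}$$
By \eqref{eq:inv}, the number
$$\psi=|f_{\{j\}}-f_\emptyset|^2+\sum_i|v_{i,\{j\}}-v_{i,\emptyset}|^2$$
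does not depend on $j$. By minimality, $b_{\{j\}}$ is orthogonal to $b_{\{j\}}-b_\emptyset$ for the energy form of $B_{\{j\}}$. This says
$$\langle f_{\{j\}},f_{\{j\}}-f_\emptyset\rangle+\sum_i\langle v_{i,\{j\}},v_{i,\{j\}}-v_{i,\emptyset}\rangle+\langle v_{j,\{j\}},f_\emptyset\rangle=0 .$$
Since all the vectors have norm one, we get $\psi/2=-\langle v_{j,\{j\}},f_\emptyset\rangle$. Hence $\psi\leq2$, and
\begin{equation}\label{eq:sum}
m\psi/2\leq\Big|\sum_jv_{j,\{j\}}\Big| .
\end{equation}
For $i\neq j$, applying \eqref{eq:inv} to the automorphism $x_i\mapsto y^{-1}x_i$ gives
$$|v_{i,\{i,j\}}-v_{i,\{i\}}|=|v_{i,\{j\}}-v_{i,\emptyset}| .$$
The right side is the same for all $i\neq j$, so it is at most $\delta=\sqrt{2/(m-1)}$. Moreover $\langle v_{i,\{i,j\}},v_{j,\{i,j\}}\rangle=\eta\leq0$. Therefore $\langle v_{i,\{i\}},v_{j,\{j\}}\rangle\leq2\delta$, and \eqref{eq:sum} yields
$$\psi^2\leq4(1/m+2\delta)<1/81 .$$

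\begin{step} Three Nielsen moves give a contradiction.\end{step}
Let $(p,q,z)$ be an ordering of $\{1,y,x_1\}$. Let $b^p$ be the minimizer for the basis $\{p^{-1}q,p^{-1}z,x_2,\dots,x_m\}$, and write $b^p[u,w]=b^p(w)-b^p(u)$. Then
$$|b^p[p,q]-b^q[p,q]|\leq\sqrt\psi,\qquad |b^p[p,z]-b^q[q,z]|\leq\sqrt\psi .$$
For the ordering $(1,y,x_1)$ this follows from the definition of $\psi$. The other cases follow by applying \eqref{eq:inv} to the automorphism $y\mapsto p^{-1}q$, $x_1\mapsto p^{-1}z$, and then applying $\pi(p)$. Consequently any two consecutive vectors in the list
$$b^p[p,z],\quad b^q[q,z],\quad b^z[q,z],\quad -b^p[p,q]$$
are within $\sqrt\psi<1/3$ of each other. So $|b_B(x_1)+b_B(y)|<1$. But the square of this norm is $2+2\eta$, which is greater than $1$ by \eqref{eq:eta}.
\end{proof}

\section{The auxiliary group}\label{sec:construction}

\subsection{Constants}
Fix a basis $\mathcal X$ of $A$, two further letters $a,b$, and a finite generating set $\Phi$ of $\Aut(A)$ that is closed under inversion. By reduction modulo primes in $\mathrm{SL}_2(\mathbb Z)$ \cite{Mar}, there is $c_0$ with the following property. For arbitrarily large $R$, the free group on $\mathcal X\cup\{a,b\}$ has a quotient $Q$ of order at most $e^{c_0R}$ in which no nontrivial word of length at most $R$ dies. Fix an integer $N>(e^{2c_0}(2n+4))^2$.

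Let $E=E_1*E_2$, where $E_1$ is free on $(\mathcal X\cup\{a,b\})\times\{1,\dots,N\}$ and $E_2$ is free of rank two. Fix $\kappa:E\to A$ and $\lambda$ as in Lemma~\ref{lem:generic}.

The rest of the construction depends on a large integer $k$. It will be important that $\lambda$ does not.

\subsection{Special edges}
Let $T=\Phi\times\{1,\dots,k\}$, and for $t=(\phi,j)$ put $\phi_t=\phi$. Let $W$ be free on $T$, and let $G=A\rtimes W$, where $t^{-1}wt=\phi_t(w)$. For $\tau\in W$ we write $\phi_\tau(w)=\tau^{-1}w\tau$.

Let $\Omega$ be a finite quotient of $G$, and let $\chi:\Omega\times\Phi\times\mathcal X\to\{1,\dots,k\}$ be a function. For $\omega\in\Omega$ and $x\in\mathcal X$, the \emph{$A$-edge} $(\omega,x)$ goes from $\omega$ to $\omega x$. For $t=(\phi,j)$, we call it \emph{$t$-special} if $\chi(\omega t,\phi,x)=j$.

A point $\omega\in\Omega$, an element $w\in A$ and a reduced word $\tau=\tau_1\cdots\tau_L$ in $W$ determine a \emph{strip}. Its level $i$, for $0\leq i\leq L$, is the path from $\omega\tau_1\cdots\tau_i$ labelled by the reduced word $\phi_{\tau_1\cdots\tau_i}(w)$. If $\tau_i=t$, then step $i$ has \emph{tail} level $i-1$ and \emph{head} level $i$. If $\tau_i=t^{-1}$, these are interchanged. In both cases a \emph{hit} of step $i$ is a $t$-special edge in its tail.

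\begin{Lemma}\label{lem:hits}
There are $L\geq2$, $\Omega$ and $\chi$ such that:
\begin{enumerate}
\item no nontrivial word of length at most $L$ in $W$ maps into the image of $A$ in $\Omega$;
\item for every $D$, each strip with $L$ steps and with $|w|$ sufficiently large has a hit at distance more than $D$ from both ends of its level.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take an even $L\geq12k\log(2n)$. Let $C$ be a Lipschitz constant and $D_0$ a bounded cancellation constant for all $\phi_\tau$ with $|\tau|\leq L$. Thus, if $w'$ is a subword of $w$, each level of the strip of $w'$ is a subpath of the corresponding level for $w$, apart from at most $D_0$ edges at each end.

Let $R\geq4D_0+C$. Call a strip \emph{critical} if its shortest level has length between $R$ and $2R$. Its levels then have length at most $2CR$. Every word of length at least $CR$ has an initial subword whose strip is critical. Hence (2) holds if every critical strip has a hit outside the first and last $D_0$ edges of its level.

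The groups $G$ and $W$ are residually finite. So we can choose $\Omega$ such that (1) holds and no nontrivial element of $A$ of length at most $2CR$ dies. Choose the values of $\chi$ independently and uniformly. In a critical strip, the odd steps have distinct head levels, and by (1) these lie in distinct cosets of the image of $A$. Thus at least $LR/4$ distinct values of $\chi$ each produce a suitable hit with probability $1/k$. The probability that there is no such hit is at most
$$e^{-LR/4k}\leq(2n)^{-3R}.$$
This event depends on at most $2CRL$ values of $\chi$. A critical strip involving a given value is determined by $\tau$, the index and label of a shortest level, and the position of the relevant edge. So each event is independent of all but at most
$$(2CRL)^2(2|T|)^L(L+1)(2n)^{2R+1}$$
others. For large $R$, the Lov\'asz local lemma \cite{AS} gives a function $\chi$ avoiding all these events.
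\end{proof}

Fix such $L$, $\Omega$ and $\chi$. Let $Y$ be the graph with vertex set $\Omega$, all the $A$-edges, and two \emph{marker} loops labelled $a$ and $b$ at each vertex. Its components $Y_v$ correspond to the cosets $v$ of the image of $A$, and there are at least four of them. Choose a base vertex in each, and put $V_v=\pi_1Y_v$.

Our graph of spaces $X$ has a single vertex space, the wedge of the graphs $Y_v$ at their base vertices. Its fundamental group is the free product $F$ of the groups $V_v$. We now describe the edge spaces.

\subsection{The $t$-edges}
Choose a code in $F(a,b)$ consisting of words $\theta_t(a)$, $\theta_t(b)$ and $u_{t,x}$, for $t\in T$ and $x\in\mathcal X$. We can take its length $K$ to satisfy $K\geq4$ and $K=O(\log k)$ as $k\to\infty$. Let $U_t$ be the subgroup generated by the words with subscript $t$.

Define $f_t:Y\to Y$ on vertices by $\omega\mapsto\omega t$. It sends a marker loop labelled $y$ to the loop labelled $\theta_t(y)$. It sends the $A$-edge $(\omega,x)$ to the path labelled
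$$\begin{cases}u_{t,x}\,\phi_t(x)&\text{if $(\omega,x)$ is $t$-special,}\\ \phi_t(x)&\text{otherwise.}\end{cases}$$
For each $t$ and $v$ there is a \emph{$t$-edge} with edge space $Y_v$. Its tail map is the inclusion, and its head map is $f_t:Y_v\to Y_{vt}$.

For a reduced path $p$, let $\nu(p)$ be its number of marker edges, and let $\bar p\in A$ be its label with the markers deleted. An \emph{$A$-path} is a path without marker edges.

\begin{Lemma}\label{lem:ft}
Let $p$ be a reduced path in $Y$, and let $q$ be the reduction of $f_t(p)$.
\begin{enumerate}
\item We have $\nu(q)\geq2\nu(p)$ and $\bar q=\phi_t(\bar p)$.
\item Every maximal marker subpath of $q$ has its label in $U_t$.
\item Every maximal $A$-subpath of $q$ is obtained by applying $\phi_t$ to an $A$-subpath of $p$ that has no $t$-special edges, except possibly its first and last.
\item The head map is $\pi_1$-injective, and the convex hulls of two distinct lifts of it have uniformly bounded intersection.
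\end{enumerate}
\end{Lemma}

\begin{proof}
Factor $f_t=\widetilde\phi\circ\iota$. Here $\iota$ fixes the vertices, applies $\theta_t$ to the markers, and inserts $u_{t,x}$ before each $t$-special edge. The map $\widetilde\phi$ is the homotopy equivalence that applies $\phi_t$ to $A$-edges and preserves marker labels.

Under $\iota$, the marker word $w$ between two consecutive $A$-edges of $p$ becomes $\theta_t(w)$, possibly multiplied by some $u_{t,x}^{-1}$ on the left and some $u_{t,x'}$ on the right. The code words are a free basis and $p$ is reduced. So the result is trivial only if $w$ is trivial and nothing is inserted. In particular, no $A$-edges cancel. The map $\widetilde\phi$ then replaces each maximal $A$-subpath by a nontrivial $A$-path. This proves (1)--(3) and injectivity.

Folding marker edges turns $\iota$ into an immersion under which each $A$-edge has exactly one preimage. By Lemma~\ref{lem:code}, each reduced marker path of length $K$ has at most one lift. Hence every reduced path of length $K$ has at most one lift. This gives (4), since $\widetilde\phi$ lifts to a quasi-isometry.
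\end{proof}

\subsection{The coded edges}
We will construct a finite graph $Z$ immersed in the rose of $E$, and assign a \emph{target} $Y_v$ to each of its components. Given these, let $\widehat Z$ have vertices $(z,\omega)$, where $\omega$ lies in the target of the component of $z$. An edge from $z$ to $z'$ with label $\varepsilon$ lifts to edges from $(z,\omega)$ to $(z',\omega\kappa(\varepsilon))$, so $\widehat Z$ covers $Z$. Send $(z,\omega)$ to $\omega$, and send an edge labelled $\varepsilon$ to the $A$-path labelled $\kappa(\varepsilon)$. This map is $\pi_1$-injective on each component. Each \emph{coded edge} will have a component of $\widehat Z$ as its edge space, and this map as its head map.

\smallskip
\noindent\emph{First kind.} Choose a permutation $v\mapsto v^+$ of the components of $Y$ without fixed points. Let $Q$ be a quotient as in Section 4.1, and let $Z_1$ be the cover of $Y$ with vertex set $\Omega\times Q$. Its components over $Y_v$ have target $Y_{v^+}$. Give each edge with letter $y$ the label $(y,i)\in E_1$, where the indices $i$ are chosen independently and uniformly.

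Consider two distinct reduced paths of length $R$ with the same sequence of letters. Equality of their labels imposes $R$ nontrivial equations on the indices, and each index occurs in at most two of them. It therefore has probability at most $N^{-R/2}$. There are at most $|\Omega|^2e^{2c_0R}(2n+4)^R$ such pairs. So for large $R$ we can choose the labels such that no word of length $R$ labels two reduced paths.

Every component of $\widehat Z$ over $Z_1$ is the edge space of a coded edge. Its tail map is the covering map to $Y_v$. Choose base vertices compatibly with these covers, and let $D_v\leq V_v$ be the intersection of the resulting finite index subgroups.

\smallskip
\noindent\emph{Second kind.} For each ordered triple of distinct components $v,v',v''$, choose an embedding $g:V_v*V_{v'}\to E_2$. We require that the images of the bases, over all triples, form a single code of very long words. We also require that the image of $\kappa g$ consists of labels of loops in $D_{v''}$. The second requirement only asks the words to lie in certain finite index subgroups of $E_2$. Random words of large even length do so with probability bounded away from zero, so both requirements can be met.

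Add the Stallings graph of the image of $g$ to $Z$, with target $Y_{v''}$. Its lift to $\widehat Z$ through the base vertices is the edge space of a coded edge, whose tail map induces $g^{-1}$.

\smallskip
This completes the definition of $Z$ and $X$. The following two properties are immediate, once the words in $E_2$ are long enough.
\begin{enumerate}
\item[(Z1)] Every sufficiently long reduced word in $E$ labels at most one path in $Z$.
\item[(Z2)] If a reduced path in a coded edge space has label $w\in E$, then its image under the tail map reduces to a path of length at most $|w|+O(1)$.
\end{enumerate}

Let $\Gamma_0=\pi_1X$. It has a presentation
\begin{equation}\label{eq:HNN}
\Gamma_0=\langle F,\ r_e\mid r_eH_er_e^{-1}=H'_e\rangle ,
\end{equation}
where $H_e$ and $H'_e$ are the images of the tail and head maps of the edge $e$. The group $H_e$ lies in the free product of one or two of the $V_v$. The group $H'_e$ lies in a further factor $V_v$, and at least one factor is involved in neither.

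\section{Hyperbolicity}\label{sec:hyp}

\begin{Proposition}\label{prop:hyp}
The group $\Gamma_0$ is hyperbolic for every $k$.
\end{Proposition}

Fix $\rho$ and the number of steps. It suffices to consider hallways in which all cross-sections are long. Each step points from its tail to its head. A cross-section is a \emph{sink} if both adjacent steps point towards it. We first show that sinks are very restricted.

\begin{Lemma}\label{lem:sink}
Every sink is coarsely an $A$-path. Its two adjacent steps are not both coded, and they are not both $t$-steps for the same $t$.
\end{Lemma}

\begin{proof}
Suppose that both steps are coded. By Lemma~\ref{lem:code}, the middle of the cross-section is parsed into code words of $\kappa$ in only one way. This determines a long word in $E$ and the vertex where its image starts. By (Z1), these determine a path in $\widehat Z$. So the two steps are the same edge of the Bass--Serre tree, which is a contradiction. Two $t$-steps with the same $t$ are excluded by Lemma~\ref{lem:ft}(4).

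If one step is coded, then the cross-section is coarsely an $A$-path by construction. Otherwise we have a $t$-step and a $t'$-step with $t\neq t'$. A marker subpath with $A$-edges on both sides, away from the ends, would have its label in $U_t\cap U_{t'}=1$. A marker subpath of length $K$ away from the ends is excluded by Lemma~\ref{lem:code}. So markers occur only near the ends.
\end{proof}

A \emph{run} is a sequence of consecutive steps, none of which is coded. It spells a word $\tau$ in $W$. This word is reduced. Indeed, Lemma~\ref{lem:sink} excludes $tt^{-1}$, and $t^{-1}t$ cannot occur because distinct lifts of $Y_v$ meet in at most a point.

\begin{Lemma}\label{lem:inward}
Suppose that two steps point towards each other, and that no step between them is coded. Then there are fewer than $L$ steps between them, and the two steps are not both coded.
\end{Lemma}

\begin{proof}
Starting from any cross-section between the two steps and following the orientations, we reach a sink. By Lemmas~\ref{lem:sink} and~\ref{lem:ft}(3), all these cross-sections are coarsely $A$-paths, and the tail of each $t$-step between them coarsely has no $t$-special edge. Thus they coarsely agree with the levels of a strip that has hits only near its ends. By Lemma~\ref{lem:hits}(2), the word $\tau$ spelled by the run has length less than $L$.

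Suppose that both steps are coded, and that they lie over components $Z'$ and $Z''$ of $Z$. Lemma~\ref{lem:sink} gives $\tau\neq1$. By Lemma~\ref{lem:hits}(1) the two targets are different, so $Z'\neq Z''$. The Stallings graphs of $\phi_\tau\kappa(\pi_1Z')$ and $\kappa(\pi_1Z'')$ read a common long word. There are only finitely many possibilities for these finite graphs, so their fiber product contains a cycle. Hence the two subgroups contain conjugate nontrivial elements. By Lemma~\ref{lem:generic}(2), $\phi_\tau$ is inner. Since $\kappa(E)$ is malnormal, $\pi_1Z'$ and $\pi_1Z''$ then contain nontrivial elements that are conjugate in $E$. This contradicts (Z1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
Consider a hallway $p_{-m},\dots,p_m$. Call one of its halves \emph{good} if all its coded steps point away from $p_0$, and in each of its maximal runs only the first $L$ steps can point towards $p_0$.

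By Lemma~\ref{lem:inward}, these conditions hold automatically beyond any coded step that points away from $p_0$. So a half that is not good has an inward step of one of two types. Either it is the first coded step, or it lies beyond position $L$ in the initial run. If neither half were good, these two steps would contradict Lemma~\ref{lem:inward}. We may therefore assume that $p_0,\dots,p_m$ is good.

Consider a maximal run of $\ell$ steps in this half, going from $p$ to $q$. We claim that
\begin{equation}\label{eq:run}
|q|\geq c\,2^\ell|p|-O(1),
\end{equation}
where $c>0$ depends only on $X$. This is clear for $\ell\leq2L$. Otherwise let $p'$ be the cross-section after $2L$ steps. The $L$ steps before $p'$ point outwards. By Lemma~\ref{lem:ft}(3), an $A$-subpath of $p'$ away from its ends pulls back through these steps to a strip whose hits lie within a distance of its ends that depends only on $X$. By Lemma~\ref{lem:hits}(2), such subpaths have length at most some $R_1$ depending only on $X$. So $\nu(p')\geq|p'|/(R_1+1)-O(1)$. Each further step doubles $\nu$, up to $O(1)$, and \eqref{eq:run} follows.

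Now consider a coded step followed by a maximal run of $\ell\geq0$ steps spelling $\tau$, together going from $p$ to $q$. Let $w\in E$ be the label of the path in the coded edge space. By Lemma~\ref{lem:ft}(1), $\bar q$ equals $\phi_\tau\kappa(w)$ up to multiplication on both sides by words of length $O(1)$. We can make $w$ cyclically reduced by appending at most one letter. So Lemma~\ref{lem:generic}(1) and (Z2) give
$$|q|\geq|\phi_\tau\kappa(w)|-O(1)\geq2|w|-O(1)\geq2|p|-O(1).$$
The coded step itself does not decrease length by more than $O(1)$. Combining this with \eqref{eq:run}, we obtain
$$|q|\geq\max\{2,c\,2^\ell\}\,|p|-O(1)\geq\gamma^{\ell+1}|p|-O(1),$$
where $\gamma\in(1,2)$ depends only on $c$. Multiplying these estimates, and using \eqref{eq:run} for the initial run, gives $|p_m|\geq c\gamma^m|p_0|-O(1)$. Theorem~\ref{thm:BF} now applies.
\end{proof}

\section{Fixed points}\label{sec:fix}

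\subsection{Energy}
An isometric action of $\Gamma_0$ on a real affine Hilbert space defines a flat bundle over $X$. A \emph{section} is a choice of a point $h(\omega)$ in the fiber over each $\omega\in\Omega$. The sections form an affine Hilbert space, with the $\ell^2$-metric.

Each letter $y\in\mathcal X\cup\{a,b\}$ acts isometrically on sections: $(yh)(\omega)$ is the parallel transport of $h(\omega y)$ back along the edge labelled $y$. Here $\omega y=\omega$ if $y$ is a marker. Each $t\in T$ acts in the same way, using the path from $\omega$ to $\omega t$ across the $t$-edge. The $2$-cells of $X$ show that $yt=t\,\theta_t(y)$ for $y\in\{a,b\}$, and that for $x\in\mathcal X$
\begin{equation}\label{eq:cells}
(xth)(\omega)=\begin{cases}(t\,u_{t,x}\phi_t(x)h)(\omega)&\text{if $(\omega,x)$ is $t$-special,}\\(t\,\phi_t(x)h)(\omega)&\text{otherwise.}\end{cases}
\end{equation}
Put
$$\En(h)=\sum_{x\in\mathcal X}|xh-h|^2,\qquad \mathcal D(h)=|ah-h|^2+|bh-h|^2,\qquad \beta(\mu)=\inf_h\big(\En(h)+\mu\mathcal D(h)\big).$$
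The purpose of the coded edges of the first kind is to give the following estimate.

\begin{Lemma}\label{lem:compare}
We have $\beta(1)\leq C_0\beta(0)$, where $C_0=\lambda^2(n+2)$ is independent of $k$.
\end{Lemma}

\begin{proof}
The part of $\widehat Z$ over $Z_1$ covers $Y$ with constant degree $d=|Q||v|$, where $|v|$ is the number of vertices in a component of $Y$. Given a section $h$, assign to each vertex of this cover the value of $h$ at its image under the head map, transported across the coded edge. The displacement along an edge of the cover equals the displacement of $h$ along a path of $\lambda$ $A$-edges.

There are $(n+2)d$ edges of $Z_1$ with a given target. For each of them, and each of the $\lambda$ positions in its code word, a given $A$-edge is used by at most one lift. By the Cauchy--Schwarz inequality, the sum of the squared displacements is at most $\lambda^2(n+2)d\,\En(h)$. Averaging over the fibers of the cover gives a section $h'$, and by convexity $\En(h')+\mathcal D(h')\leq C_0\En(h)$.
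\end{proof}

\begin{Proposition}\label{prop:energy}
If $k$ is sufficiently large, then $\beta(1)=0$ for every isometric action of $\Gamma_0$ on a real affine Hilbert space.
\end{Proposition}

\begin{proof}
Suppose that for infinitely many $k$ there is an action with $\beta(1)>0$. We take limits along a nonprincipal ultrafilter on these $k$, and we suppress the index $k$.

\setcounter{step}{0}
\begin{step} We choose a weight for which the markers carry almost no energy.\end{step}
Let $J=\lfloor(\log k)^{1/4}\rfloor$. The numbers $\beta(K^{-Ji})$, for $0\leq i\leq J$, decrease with $i$ and lie between $\beta(1)/C_0$ and $\beta(1)$. So there is $\mu$ with
$$K^{-J^2}\leq\mu\leq K^{-J}\qquad\text{and}\qquad\beta(K^J\mu)\leq C_0^{1/J}\beta(\mu).$$
Since $K=O(\log k)$, we have $\mu k\to\infty$. Also $K^r\mu\to0$ for each fixed $r$. Rescale the metric so that $\beta(\mu)=1$.

Call a sequence of sections $h$ \emph{admissible} if $\En(h)$ is bounded and $K^r\mu\mathcal D(h)\to0$ for every $r\geq0$. Every admissible sequence has $\lim\En(h)\geq1$. Near-minimizers for $\beta(K^J\mu)$ are admissible and have $\lim\En(h)=1$. Admissibility is preserved by affine combinations and by adding bounded sequences of vectors. In particular, it is preserved by applying a fixed element of $A$.

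An admissible sequence defines a cocycle $b_h(w)=(wh-h)$ of $A$, with values in the ultraproduct of the underlying linear spaces. These cocycles form an affine space $\mathcal C$ that is closed under adding coboundaries. The minimum energy on $\mathcal C$ with respect to $\mathcal X$ is $1$, and it is attained.

\begin{step} The automorphisms in $\Phi$ are realized by isometries.\end{step}
Fix $\phi\in\Phi$, finitely many admissible sequences $h$, and finitely many words $w\in A$, including $\mathcal X$. We claim that there is a sequence $t=(\phi,j)$, with $j$ depending on $k$, such that each $th$ is admissible and
\begin{equation}\label{eq:transport}
b_{th}(w)=U\,b_h(\phi(w)),
\end{equation}
where $U$ is the orthogonal operator given by the linear parts of $t$.

Let $g$ be admissible and let $x\in\mathcal X$. For each $\omega'\in\Omega$ there is exactly one $t\in\{\phi\}\times\{1,\dots,k\}$ for which $(\omega't^{-1},x)$ is $t$-special. The word $u_{t,x}$ has length $K$ and acts separately on each fiber. So \eqref{eq:cells} gives
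$$\frac1k\sum_{t\in\{\phi\}\times\{1,\dots,k\}}|xtg-t\phi(x)g|^2\leq\frac{K^2\,\mathcal D(\phi(x)g)}{k}=\frac{K^2\mu\,\mathcal D(\phi(x)g)}{\mu k}\longrightarrow0 .$$
Hence, for any finite collection of pairs $(x,g)$, one choice of $t$ makes all the errors $|xtg-t\phi(x)g|$ tend to $0$. Apply this to the finitely many $A$-translates $g$ of the given sequences that arise when the words $w$ are read one letter at a time. We get $|wth-t\phi(w)h|\to0$. This proves \eqref{eq:transport} and bounds $\En(th)$. Finally, $\mathcal D(th)\leq2K^2\mathcal D(h)$, so $th$ is admissible.

\begin{step} We apply Proposition~\ref{prop:nielsen}.\end{step}
By \eqref{eq:transport}, the infimum on $\mathcal C$ of the energy for a basis $B$ is at most the infimum for $\phi B$. Since $\Phi$ is a symmetric generating set, all these infima equal $1$. Moreover, if $b_h$ is a minimizer for $\phi B$, then $b_{th}$ is a minimizer for $B$. So every basis $B$ has a minimizer $b_B$, which is unique by strict convexity.

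Given $B,B',w,w'$, apply Step 2 to sequences representing $b_{\phi B}$ and $b_{\phi B'}$. We obtain a single $U$ with
$$b_B(w)=Ub_{\phi B}(\phi w)\qquad\text{and}\qquad b_{B'}(w')=Ub_{\phi B'}(\phi w').$$
Thus \eqref{eq:inv} holds for $\alpha\in\Phi$, and hence for all $\alpha\in\Aut(A)$. Proposition~\ref{prop:nielsen} gives $b_B=0$, whereas $b_B$ has energy $1$.
\end{proof}

\subsection{Finite-dimensional actions}
Fix $k$ as in Proposition~\ref{prop:energy}. We now use the coded edges of the second kind.

\begin{Proposition}\label{prop:common}
Let $\Gamma_0$ act isometrically on a finite-dimensional Euclidean space. Then all the groups $V_v$ have the same fixed set $P$. It is nonempty and $\Gamma_0$-invariant.
\end{Proposition}

\begin{proof}
A nonnegative quadratic polynomial on a finite-dimensional space attains its infimum. So by Proposition~\ref{prop:energy} there is a section with $\En(h)=\mathcal D(h)=0$. Hence each $\Fix(V_v)$ is a nonempty affine subspace.

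For distinct $v,v',v''$, some stable letter $r$ conjugates $V_v*V_{v'}$ into $D_{v''}$. Therefore
$$\Fix(V_{v''})\subseteq\Fix(D_{v''})\subseteq r\big(\Fix(V_v)\cap\Fix(V_{v'})\big).$$
Since this holds for all triples, the spaces $\Fix(V_v)$ all have the same dimension, and both inclusions are equalities. It follows that $\Fix(V_v)=\Fix(D_v)=P$ is independent of $v$.

Each group $H_e$ in \eqref{eq:HNN} lies in $F$ and contains some $D_v$, so $\Fix(H_e)=P$. Thus $r_eP=\Fix(H'_e)\supseteq P$, and equality holds by dimension.
\end{proof}

\section{Main proof}\label{sec:main}

We use the following consequence of small cancellation theory over hyperbolic groups.

\begin{Theorem}[{\cite{Ols}; see also \cite[Theorem 2.4 and its proof]{Osin}}]\label{thm:Ols}
Let $H$ be a nonelementary subgroup of a torsion-free hyperbolic group $\Lambda$, and let $z\in\Lambda$. There is $h\in H-\{1\}$ such that $\Lambda/\langle\!\langle zh^{-1}\rangle\!\rangle$ is hyperbolic.
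\end{Theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:fix}]
\setcounter{step}{0}
\begin{step} We rewrite $\Gamma_0$ as a tree of free groups.\end{step}
For each edge $e$ of $X$, let
$$L_e=H_e*\langle r_e\rangle,\qquad C_e=H_e*r_eH_er_e^{-1}\leq L_e .$$
The groups $H_e$ and $H'_e$ lie in complementary free factors of $F$, so $C_e$ embeds in $F$ as $H_e*H'_e$. By \eqref{eq:HNN}, $\Gamma_0$ is the fundamental group of the star of groups with center $F$, leaves $L_e$ and edge groups $C_e$.

\begin{step} We enlarge the edge groups.\end{step}
Let $y_e$ be an element of a basis of $H_e$, and put $z_e=r_e^3y_er_e^{-2}$. Then $\langle C_e,z_e\rangle=C_e*\langle z_e\rangle$ in $L_e$. To see this, take a path of three $r_e$-edges with vertices $0,1,2,3$. Attach roses for $H_e$ at $0$ and $1$, and add a $y_e$-edge from $3$ to $2$. This graph immerses in the rose of $L_e$, and it has the stated fundamental group.

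Let $V_{v(e)}$ be a factor of $F$ that is involved in neither $H_e$ nor $H'_e$. For any nontrivial $h_e\in V_{v(e)}$, the group $C_e*\langle z_e\rangle$ embeds in $F$ by $z_e\mapsto h_e$. So imposing the relation $z_e=h_e$ only replaces the edge group $C_e$ by $C_e*\langle z_e\rangle$. The result is again a star of finite rank free groups. In particular, it is torsion-free and contains $F$.

By Proposition~\ref{prop:hyp}, we can therefore apply Theorem~\ref{thm:Ols} to one edge at a time, with $z=z_e$ and $H=V_{v(e)}$. We obtain a hyperbolic group
$$\Gamma=\Gamma_0/\langle\!\langle\, r_e^3y_er_e^{-2}h_e^{-1}\text{ for all } e\,\rangle\!\rangle ,$$
which is the fundamental group of a finite tree of finite rank free groups. It contains $F$, so it is nonelementary.

\begin{step} Finite-dimensional actions of $\Gamma$ have fixed points.\end{step}
Let $\Gamma$ act isometrically on a finite-dimensional Euclidean space, and let $V$ be any of the groups $V_v$. By Proposition~\ref{prop:common}, $P=\Fix(V)$ is nonempty and invariant, and $F$ acts trivially on it. In particular, $y_e$ and $h_e$ act trivially on $P$. The new relations then show that each $r_e$ acts trivially on $P$. So $\Fix(\Gamma)=P$, which proves Theorem~\ref{thm:fix}.

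If a subgroup of finite index $d$ mapped onto $\mathbb Z$, it would act on $\mathbb R$ by translations without a fixed point. The induced action of $\Gamma$ on $\mathbb R^d$ would have no fixed point either. Finite index subgroups are finitely generated, so their abelianizations are finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A nontrivial finitely generated group maps onto $\mathbb Z$ if it is locally indicable, or poly-free, or a subgroup of a right-angled Artin group. This gives (1) and the first part of (2). The second part follows from Agol's theorem that cocompactly cubulated hyperbolic groups are virtually special \cite{Agol}.

If a nontrivial group with finite abelianization is residually $p$-finite, then $p$ divides the order of that abelianization. This gives (3).

By Theorem~\ref{thm:fix}, $H^1(\Gamma,\pi)=0$ for every finite-dimensional orthogonal representation $\pi$. By Weil's rigidity theorem \cite{Weil}, every conjugacy class of homomorphisms to a compact Lie group is open. Compactness of the space of homomorphisms gives (4).

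For (5), apply Theorem~\ref{thm:fix} to the regular representation of a finite quotient. The indicator function of the image of $V$ is fixed by $V$. It is therefore fixed by $\Gamma$, and so it is constant.
\end{proof}

\end{document}
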